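\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
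\newcommand{\bftau}{\boldsymbol\tau}
\newcommand{\bfnu}{\boldsymbol\nu}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfG}{\mathsf G}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfL}{\mathsf L}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\psm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ChowHat}[1]{\widehat{\mathrm{CH}}{}^{#1}}
\newcommand{\ChowBar}[1]{\overline{\mathrm{CH}}{}^{#1}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\KM}{\mathrm{KM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
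\numberwithin{equation}{section}

\title{Arithmetic special cycles and Siegel modular forms\\ with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the generating series of arithmetic special cycles on a compact orthogonal Shimura variety over a totally real field, in the Gillet--Soul\'e Chow group of the canonical model with integer coefficients. In every codimension, a non-zero multiple of this series is a Hilbert--Siegel modular form modulo an explicit finite-dimensional space of archimedean classes. Among the spaces containing the classes of special cycles, this is the smallest for which modularity holds. It maps to zero in the arithmetic Chow group with complex coefficients, so we obtain the conjecture whose Fourier--Jacobi part was proved by Sankaran. It can contain non-algebraic classes, so the same conjecture is false with rational coefficients. We also show that, at small level, the special cycles attached to a lattice generate a finitely generated subgroup of the Chow group.
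\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines to what extent the generating series of arithmetic special cycles on a compact orthogonal Shimura variety is a Siegel modular form before any extension of scalars.

Let $F$ be a totally real field of degree $d$, with real embeddings $\sigma_1,\dots,\sigma_d$. Let $V$ be an \emph{anisotropic} quadratic space over $F$, of signature $(p,2)$ at $\sigma_1$ and positive definite at the other real places. A neat compact open subgroup $K\subset \mathrm{GSpin}(V)(\bbA_f)$ determines a smooth projective Shimura variety $X_K$ of dimension $p$. Let $X$ be a connected component of $X_K$, or a union of components, with its canonical model over a number field $E\subset\bbC$. After adjoining $\sqrt{-1}$ if necessary, we suppose that $E\not\subset\bbR$.

Fix $1\le n\le p$ and put $\kappa=p/2+1$. Let $\calS=S(V(\bbA_f)^n)^K$ be the space of $K$-invariant Schwartz functions, and $\calS_\bbZ$ the subgroup of integer-valued ones. Kudla's special cycles \cite{Kudla97}, equipped with the Green currents $\lie g^o(T,\bfv,\varphi)$ of Garcia and Sankaran \cite{GS}, give classes $\widehat Z(T,\bfv,\varphi)$ in the Gillet--Soul\'e group $\ChowHat n(X)$. Here $T\in\Sym_n(F)$, $\varphi\in\calS_\bbZ$, and $\bfv$ is the imaginary part of a point $\bftau$ of the Hilbert--Siegel half-space $\bbH_n^d$. We are concerned with the series
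\[
\widehat\phi_n(\bftau,\varphi)=\sum_{T\in\Sym_n(F)}\widehat Z(T,\bfv,\varphi)\,q^T .
\]

Kudla conjectured that series of this kind are modular. In the ordinary Chow group tensored with $\bbC$, and for $F=\bbQ$, this is a theorem of Borcherds, Zhang and Bruinier--Raum \cite{Borcherds,Zhang,BR}, which Howard and Madapusi \cite{HM} extended to integral models. For general $F$, Yuan, Zhang and Zhang \cite{YZZ} treated divisors, and conditional results in higher codimension appear in \cite{YZZ,Kudla21}. Raum \cite{Raum} has recently proved the unitary analogue over all CM fields.

For arithmetic cycles on $X$, Sankaran \cite{Sankaran} proved that $\widehat\phi_1$ is modular, and that the Fourier--Jacobi coefficients of $\widehat\phi_n$ with index of size $n-1$ are Jacobi forms. He left the modularity of $\widehat\phi_n$ as a conjecture; see also the survey \cite{BZ}. His results concern the group $\ChowHat n_\bbC(X)$, in which one allows complex linear combinations both of cycles and of relations. Passing to this group kills all torsion. It also kills the whole linear span of the image of Beilinson's regulator.

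We work instead in $\ChowHat n(X)$. Let $\sfH=H^{n-1,n-1}(X(\bbC),\bbR)$, realized by harmonic forms. Write $\calH$ for harmonic projection, and $\sfa(g)$ for the arithmetic class $(0,g)$. Two subspaces of $\sfH$ will play a role. The first, $\calN$, is spanned by the classes of connected special cycles of codimension $r\le n-1$, multiplied by the $(n-1-r)$th power of the K\"ahler class. The normalizations of the Green currents in \cite{GS} and \cite{Sankaran} differ by elements of $\calN$, and we always work modulo this space. The second is
\begin{equation}\label{eqn:R}
\calR=\calN+\mathrm{span}_\bbR\big\{\calH\lie g^o(T,\bfv,\varphi)-\calH\lie g^o(T,\tilde\bfv,\varphi)\big\},
\end{equation}
where $T$, $\bfv$, $\tilde\bfv$ and $\varphi\in\calS_\bbZ$ are arbitrary.

\begin{theorem}\label{thm:main}
For a real subspace $W$ with $\calN\subset W\subset\sfH$, the following are equivalent.
\begin{enumerate}[(a)]
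\item For each $\varphi\in\calS_\bbZ$ there are an integer $k\ge1$, finitely many classes $\widehat Z_i\in\ChowHat n(X)$, and Hilbert--Siegel modular forms $f_i$ and $g$ of weight $\kappa$ such that, for all $T$ and $\bfv$,
\begin{equation}\label{eqn:main}
k\,\widehat Z(T,\bfv,\varphi)=\sum_i c_{f_i}(T)\,\widehat Z_i+\sfa\big(c_g(T,\bfv)\big)\quad\text{in }\ChowHat n(X)/\sfa(W).
\end{equation}
The $f_i$ are holomorphic with integer Fourier coefficients. The form $g$ is smooth and of moderate growth, and its Fourier coefficients are smooth real $(n-1,n-1)$-forms on $X(\bbC)$.
\item The same holds, with \eqref{eqn:main} required only after tensoring with $\bbQ$.
\item $W\supset\calR$.
\end{enumerate}
\end{theorem}

The integer $k$ is independent of $T$, so (a) includes a uniform bound on the torsion among special cycles. It comes from the following finiteness theorem. Our conventions for an even lattice $L$ and its dual $L^*$ are given in \S\ref{sec:notation}.

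\begin{theorem}\label{thm:fg}
Let $L\subset V$ be an even lattice. Suppose that $K$ preserves $L$ and acts trivially on $L^*/L$, and that every element of $F^\times$ in the image of $K$ under the spinor similitude is a square. Then the special cycle classes attached to all $T$ and all functions $(L^*/L)^n\to\bbZ$ generate a finitely generated subgroup of $\CH^n(X)$.
\end{theorem}

By Chevalley's theorem on units, these hypotheses hold for all sufficiently small $K$. Our last result describes the size of $\calR$.

\begin{theorem}\label{thm:R}
\begin{enumerate}[(i)]
\item If $p>2n$, then $\calR=\calN$.
\item For all $p$ and $n$, the space $\calR$ lies in the real span of the image of Beilinson's regulator $\CH^n(X,1)\to\sfH$. Consequently $\widehat\phi_n$ is a Hilbert--Siegel modular form of weight $\kappa$ for the Weil representation, with values in $\ChowHat n_\bbC(X)$.
\item Over every $F$ there are examples with $p=n=2$ in which $\calR$ is not contained in the span of the algebraic classes. In these examples $\widehat\phi_2$ is not modular with rational coefficients, even modulo all algebraic classes.
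\end{enumerate}
\end{theorem}

Taking Fourier--Jacobi coefficients in (ii) gives back the theorem of \cite{Sankaran}. Part (iii) is a case of Theorem \ref{thm:middle}, which applies whenever $p=2n-2$ and places automorphic parts of the middle cohomology inside $\calR$.

The proofs run as follows. In Section \ref{sec:vary} we show that the antiholomorphic derivative of $\widehat\phi_n$ is a theta series, and that its relevant harmonic components vanish as soon as they are exact. This gives (b)$\Rightarrow$(c). In Section \ref{sec:div} we show that, modulo $\calR$, arithmetic special cycles are images of line bundles on smaller Shimura varieties. A Sturm bound in genus one then expresses a cycle of discriminant $D$ through cycles of discriminant about $D^{1-1/n}$. We use this descent twice. With an archimedean Sturm bound, it gives convergence and modularity (Section \ref{sec:I}). With a Sturm bound modulo $\ell$ that is uniform in $\ell$ and in the level, it gives finite generation (Section \ref{sec:II}). There the congruence subgroup property is used to remove torsion from Picard groups.

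Several ideas come from earlier work. The reduction to divisors goes back to \cite{Zhang,YZZ}, and we use Sankaran's decomposition of the Green currents. Proving convergence by reduction theory and a quantitative Sturm bound is Pollack's method \cite{Pollack}, which we adapt to series that are neither holomorphic nor cuspidal. Enlarging $V$ by a definite lattice is Borcherds' embedding trick, as used in \cite{YZZ}. The variation of Green functions in $\bfv$ was studied for divisors in \cite{ES}. Links between theta lifts, Borcherds products and higher Chow cycles were explored by Garcia \cite{Garcia} and Ma \cite{Ma}.

We do not decide whether one can take $k=1$ in \eqref{eqn:main}. As in \cite{Sankaran}, we work over the number field $E$ and discard $\calN$, so we make no claim about heights on integral models.

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}
\begin{itemize}
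\item $\calO$ is the ring of integers of $F$, $\lie d$ its different, and $\bbA_f$ its ring of finite adeles.
\item $A'$ is the transpose of a matrix $A$. We put $\Tr A=\sum_i\tr\sigma_i(A)$, $e(A)=\exp(2\pi i\Tr A)$ and $q^T=e(T\bftau)$. The conditions $T\ge0$ and $T>0$ are imposed at all real places.
\item $|\cdot|$ denotes a fixed norm on any real vector space that occurs, and $\|\bfv\|$ is the largest eigenvalue of the matrices $\sigma_i(\bfv)^{\pm1}$. In estimates, the constants $A$ and $C$ may change from line to line.
\item For $\bfx\in V^n$ let $T(\bfx)=(\langle\bfx_i,\bfx_j\rangle)$, and let $V^n_T=\{\bfx: T(\bfx)=T\}$. Since $V$ is anisotropic, $\bfx\colon F^n\to V$ and $T(\bfx)$ have the same kernel. We write $\bfx=(\bfx_1,\bfy)$ and $T=\psm{T_1&T_{12}\\T_{12}'&T_2}$, with $T_1\in F$.
\item Light letters denote components at $\sigma_1$. Thus $x=\sigma_1(\bfx)$, $\tau=\sigma_1(\bftau)$ and $v=\sigma_1(\bfv)=aa'$, with $a\in\GL_n(\bbR)$.
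\item A lattice $L$ is \emph{even} if $\langle\bfx,\bfx\rangle\in\lie d^{-1}$ for all $\bfx\in L$. Its dual is $L^*=\{\bfx:2\langle\bfx,L\rangle\subset\lie d^{-1}\}$.
\end{itemize}

\subsection{Arithmetic Chow groups}
The group $\ChowHat n(X)$ of \cite{GilletSoule} consists of pairs $(Z,g)$, where $Z$ is a cycle with integer coefficients and $g$ is a real Green current for $Z$ on $X(\bbC)$. Currents are taken modulo $\mathrm{im}\,\partial+\mathrm{im}\,\dbar$, and pairs modulo principal arithmetic cycles.

We use the invariant K\"ahler metric on $X(\bbC)$. By \cite[\S5.1]{GilletSoule}, the subgroup of classes with harmonic curvature is
\[
\ChowBar n(X)=\big(Z^n(X)\oplus\sfH\big)\big/\big\langle(\mathrm{div}f,-\calH\log|f|^2)\big\rangle,
\]
and $(Z,g)\mapsto(Z,\calH g)$ is a projection onto it, written $\widehat Z\mapsto\overline Z$. Let $\sfL^*$ be the adjoint of the Lefschetz operator, and $\mathbb G$ the Green operator of the Laplacian. By the K\"ahler identities, a constant multiple $\sfG$ of $\mathbb G\sfL^*$ satisfies $\ddc\sfG\omega=\omega-\calH\omega$ for closed $(n,n)$-forms $\omega$. Hence a class with curvature $\omega$ decomposes as
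\begin{equation}\label{eqn:split}
\widehat Z=\overline Z+\sfa(\sfG\omega).
\end{equation}

The kernel of $\sfa\colon\sfH\to\ChowBar n(X)$ is countable. Up to normalization it is the image of Beilinson's regulator \cite[\S\S3.3, 3.5]{GilletSoule}. Its real span maps to zero in $\ChowHat n_\bbC(X)$, and contains $\calN$. To see the latter, let $Z$ be an $E$-subvariety of codimension $n-1$ with field of constants $E'$. As $E\not\subset\bbR$, the geometric components of $Z$ correspond to distinct archimedean places of $E'$. The functions $\log|u|$ with $u\in E'^\times$ therefore span all real functions on the set of components.

\subsection{Special cycles and Green forms}
Each component of $X(\bbC)$ has the form $\Gamma\backslash\bbD^+$. Here $\bbD^+$ is a component of the space of oriented negative planes in $V\otimes_{\sigma_1}\bbR$, and $\Gamma\subset\SO(V)$ is cut out by a conjugate $hKh^{-1}$. We write formulas for $h=1$. On the other components one translates $\varphi$ and $L$ by $h$, and sums over $\Gamma$-orbits include a sum over components.

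For $\bfx\in V^n$, let $\bbD^+_x$ be the locus of planes orthogonal to $x$, and let $Z(\bfx)$ be the cycle $\Gamma_\bfx\backslash\bbD_x^+\to X(\bbC)$. The cycle $Z(T,\varphi)^\natural=\sum_{\bfx\in\Gamma\backslash V_T^n}\varphi(\bfx)Z(\bfx)$ is defined over $E$. It is zero unless $T\ge0$, and its codimension is the rank of $T$. Let $\calE$ be the metrized tautological bundle and $\widehat\omega=-\widehat c_1(\calE)$. If $\Omega$ is the curvature of $\widehat\omega$, then $-\Omega$ is the K\"ahler form.

We recall the constructions of \cite{KM,GS}, in the normalization of \cite[\S2.5]{Sankaran}. Define $R(x,z)\ge0$ by requiring $\tr T(x)+R(x,z)$ to be the majorant attached to $z\in\bbD^+$. For a single vector $x_1$, put $\nu^o(x_1)=e^{-2\pi R(x_1,z)}$. The normalized Kudla--Millson form $\varphi^o_\KM(x_1)$ is closed, and
\[
\varphi_\KM^o(0)=\Omega,\qquad u\tfrac{\partial}{\partial u}\varphi^o_\KM(\sqrt u\,x_1)=-\ddc\nu^o(\sqrt u\,x_1).
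\]
For a tuple $x$ one sets
\begin{gather*}
\varphi^o_\KM(x)=\bigwedge_i\varphi^o_\KM(x_i),\qquad \nu^o(x)=\sum_i\nu^o(x_i)\bigwedge_{j\ne i}\varphi^o_\KM(x_j),\\
\lie g^o(x)=\mathop{\mathrm{CT}}_{s=0}\int_1^\infty\nu^o(\sqrt u\,x)\frac{du}{u^{1+s}}.
\end{gather*}
These are invariant under $\Or(n)$. If the $x_i$ are linearly independent, the integral converges as a current at $s=0$, and $\ddc\lie g^o(x)+\delta_{\bbD^+_x}=\varphi^o_\KM(x)$. Put
\[
\lie g^o(T,\bfv,\varphi)=\sum_{\bfx\in V^n_T}\varphi(\bfx)\lie g^o(xa),\qquad \omega(T,\bfv,\varphi)=\sum_{\bfx\in V_T^n}\varphi(\bfx)\varphi^o_\KM(xa).
\]
Over a compact subset of $\bbD^+$, all but finitely many terms are smooth, and they decay like a Gaussian together with their derivatives. This justifies the termwise operations below. If $(Z_0,g_0)$ is a representative of $\widehat\omega^{n-\mathrm{rk}\,T}$ in general position, then
\[
\widehat Z(T,\bfv,\varphi)=\big(Z(T,\varphi)^\natural\cdot Z_0,\ \lie g^o(T,\bfv,\varphi)+g_0\wedge\delta_{Z(T,\varphi)^\natural}\big).
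\]
This class has curvature $\omega(T,\bfv,\varphi)$.

Directly from the definitions, for $\gamma\in\GL_n(F)$ we have
\begin{equation}\label{eqn:linear}
\widehat Z(\gamma'T\gamma,\bfv,\varphi)=\widehat Z(T,\gamma\bfv\gamma',\varphi(\,\cdot\,\gamma)),
\end{equation}
and likewise for $\lie g^o$. By $\Or(n)$-invariance, $\lie g^o(xa)$ depends only on the tensor $xvx'$. Thus $\lie g^o(T,\bfv,\varphi)$ depends on $\bfv$ only through $\sigma_1(T)v\sigma_1(T)$.

Suppose that $T=\diag(0,T_2)$, and let $\bfv_2$ be the lower right block of $\bfv$. We have $\nu^o(0,y)=\varphi^o_\KM(y)+\Omega\wedge\nu^o(y)$. The first summand contributes to $\calH\lie g^o(T,\bfv,\varphi)$ the constant term of $s^{-1}\calH\omega(T_2,\bfv_2,\varphi(0,\cdot))$, which is zero. Therefore
\begin{equation}\label{eqn:degenerate}
\begin{aligned}
\calH\lie g^o(T,\bfv,\varphi)&=\Omega\wedge\calH\lie g^o(T_2,\bfv_2,\varphi(0,\cdot)),\\
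\overline Z(T,\bfv,\varphi)&=\widehat\omega\cdot\overline Z(T_2,\bfv_2,\varphi(0,\cdot)).
\end{aligned}
\end{equation}
In particular, multiplication by $\Omega$ maps the spaces $\calN$ and $\calR$ in genus $n-1$ into those in genus $n$.

Finally, if $T\not\ge0$, then $\lie g^o(T,u\bfv,\varphi)\to0$ as $u\to\infty$. So $\calH\lie g^o(T,\bfv,\varphi)\in\calR$ for such $T$.

\subsection{Hilbert--Siegel modular forms}\label{sec:forms}
Let $\widetilde\Sp_n(F)$ be the inverse image of $\Sp_n(F)$ in the product of the real metaplectic groups. Let $J(\gamma,\bftau)$ be its automorphy factor of parallel weight $1/2$. This group acts on $S(V(\bbA_f)^n)$ through the finite Weil representation $\rho$; see \cite[\S2.6]{Sankaran}. A \emph{modular family} of weight $\kappa$ is a function $\phi(\bftau,\varphi)$, linear in $\varphi$, such that
\begin{equation}\label{eqn:family}
\phi(\gamma\bftau,\rho(\gamma)\varphi)=J(\gamma,\bftau)^{2\kappa}\phi(\bftau,\varphi)\qquad(\gamma\in\widetilde\Sp_n(F)).
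\end{equation}
A \emph{modular form} is a smooth function with the corresponding transformation law under some subgroup of finite index in $\widetilde\Sp_n(\calO)$. It has \emph{moderate growth} if it is $O(\|\bfv\|^A)$. For functions with values in differential forms, we impose this after pairing with each test form.

We use two known modular families. The first is the Kudla--Millson series \cite{KM},
\[
\Theta_\KM(\bftau,\varphi)=\sum_T\omega(T,\bfv,\varphi)q^T.
\]
The second is the series $\sum_{t\ge0}Z(t,\varphi)q^t$ of special divisors in the Picard group, with constant term $\varphi(0)[\calE^\vee]$. By \cite{Borcherds} and \cite[Theorem 1.3]{YZZ}, its image under any homomorphism to $\bbC$ is a holomorphic modular family. This second result does not require $V$ to be anisotropic.

\section{Varying the Green currents}\label{sec:vary}

We first introduce the theta series that will be the derivative of $\widehat\phi_n$. The behaviour of the forms $\nu^o$ under the Weil representation was studied in \cite[\S2.5]{GS}.

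\begin{lemma}\label{lem:fock}
There is a symmetric matrix $\bfnu^o(x)$ of $(n-1,n-1)$-forms on $\bbD^+$, each a polynomial in $x$ times $e^{-2\pi R(x,z)}$, with the following properties.
\begin{enumerate}[(i)]
\item $\bfnu^o(xu)=u'\bfnu^o(x)u$ for $u\in\Or(n)$. The diagonal blocks of $\bfnu^o(x_1,y)$ are $\nu^o(x_1)\varphi_\KM^o(y)$ and $\varphi^o_\KM(x_1)\wedge\bfnu^o(y)$.
\item The $(0,1)$-forms on $\bbH_n^d$ given by
\[
\Xi(\varphi)=\frac1{2i}\sum_{\bfx\in V^n}\varphi(\bfx)\,\tr\big(\bfnu^o(xa)\,a^{-1}d\overline\tau\,a'^{-1}\big)\,q^{T(\bfx)}
\]
form a modular family of weight $\kappa$.
\item Let $\dbar^*$ be the formal adjoint of $\dbar$ on $\bbH_n^d$, for the Petersson metric. Then $\dbar^*\Xi$ is a non-zero constant multiple of $\sfL^*\Theta_\KM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z\in\bbD^+$ and a unitary coframe $\xi_1,\dots,\xi_p$ at $z$, coming from an orthonormal basis of $z^\perp$. Multiply all forms by $e^{-2\pi\tr T(x)}$ and pass to the Fock model. This is the polynomial ring in variables $w_{\alpha i}$, with $1\le\alpha\le p+2$ and $1\le i\le n$, and the Gaussian corresponds to $1$. Put
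\[
\zeta_i=\sum_{\alpha\le p}w_{\alpha i}\xi_\alpha,\qquad\tilde\zeta_i=\sum_{\alpha\le p}w_{\alpha i}\overline\xi_\alpha.
\]
By \cite{KM}, the Kudla--Millson form is $\Phi=\prod_i(c_0\,\zeta_i\wedge\tilde\zeta_i)$ for a constant $c_0\neq0$. Treating the $\zeta_i$ and $\tilde\zeta_i$ as odd variables, define
\[
\bfnu_{ij}=\frac1{2c_0}\big(\partial_{\tilde\zeta_j}\partial_{\zeta_i}+\partial_{\tilde\zeta_i}\partial_{\zeta_j}\big)\Phi .
\]
Part (i) is immediate. Under the maximal compact subgroup $\widetilde U(n)$, the vector $\Phi$ has type $\det^\kappa$. So $\bfnu$ has type $\det^\kappa\otimes\Sym^2(\bbC^n)^\vee$, which is the type of a $(0,1)$-form of weight $\kappa$. Part (ii) is then the automorphy of theta series.

For (iii), lift forms to the group. There $\dbar^*$ is, up to a constant, contraction with the matrix of raising operators. On polynomials in the $w_{\alpha i}$ with $\alpha\le p$, these operators are a constant times multiplication by $r_{ij}=\sum_{\alpha\le p}w_{\alpha i}w_{\alpha j}$. On the other hand, $\sfL^*$ is a multiple of $\sum_\alpha\partial_{\overline\xi_\alpha}\partial_{\xi_\alpha}$. By the chain rule, this operator sends $\Phi$ to $c_0\sum_{i,j}r_{ij}\bfnu_{ij}$.
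\end{proof}

From now on $\eta$ denotes a complex harmonic form of type $(p-n+1,p-n+1)$. We view it as the functional $\eta(g)=\int_{X(\bbC)}g\wedge\eta$ on currents, so that $\eta(g)=\eta(\calH g)$. Put
\[
c_\eta(T,\bfv,\varphi)=\eta\big(\lie g^o(T,\bfv,\varphi)\big),\qquad \Xi_\eta(\varphi)=\eta\big(\Xi(\varphi)\big).
\]

We will use the star product formula of \cite{GS}, in the form given in \cite[Proposition 4.1]{Sankaran}, for invertible $T$ only. Take $a=\psm{1&0\\\theta&1}\diag(\sqrt{v_1},a_2)$ and put $\tilde x=x_1+y\theta$. The formula states that, modulo $\mathrm{im}\,\partial+\mathrm{im}\,\dbar$,
\begin{equation}\label{eqn:star}
\lie g^o(T,\bfv,\varphi)\equiv\sum_{\bfx\in V_T^n}\varphi(\bfx)\Big(\lie g^o(\sqrt{v_1}\tilde x)\,\delta_{\bbD^+_y}+\varphi^o_\KM(\sqrt{v_1}\tilde x)\wedge\lie g^o(ya_2)\Big).
\end{equation}

\begin{lemma}\label{lem:variation}
Let $\eta\in\calN^\perp$. Then $c_\eta(T,\bfv,\varphi)$ is smooth in $\bfv$, with differential
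\begin{equation}\label{eqn:variation}
-\eta\Big(\sum_{\bfx\in V_T^n}\varphi(\bfx)\tr\big(\bfnu^o(xa)\,a^{-1}dv\,a'^{-1}\big)\Big).
\end{equation}
Thus $\Xi_\eta(\varphi)=\sum_T\dbar c_\eta(T,\bfv,\varphi)\,q^T$. In particular, $\eta\in\calR^\perp$ if and only if $\Xi_\eta$ vanishes on $\calS$.
\end{lemma}

\begin{proof}
Suppose first that $T$ is invertible. Apply $v_1\partial/\partial v_1$ to \eqref{eqn:star}, keeping $\theta$ and $a_2$ fixed. The term indexed by $\bfx$ becomes
\[
-\nu^o(\sqrt{v_1}\tilde x)\,\delta_{\bbD_y^+}-\ddc\nu^o(\sqrt{v_1}\tilde x)\wedge\lie g^o(ya_2)\equiv-\nu^o(\sqrt{v_1}\tilde x)\,\varphi^o_\KM(ya_2)=-\bfnu^o_{11}(xa).
\]
This proves \eqref{eqn:variation} along the lines on which $v^{-1}$ moves in the direction $e_1e_1'$. By \eqref{eqn:linear}, it holds for the directions $\xi\xi'$ with $\xi\in\bbQ^n$. These span $\Sym_n(\bbR)$ and \eqref{eqn:variation} is smooth, so the claim follows.

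If $T$ is singular, we may assume that $T=\diag(0,T_2)$, and take $a=\psm{*&*\\0&a_2}$. Then $xa=(0,ya_2)$. Lemma \ref{lem:fock}(i), with $u=\diag(-1,1_{n-1})$, gives
\[
\bfnu^o(xa)=\diag\big(\varphi^o_\KM(ya_2),\ \Omega\wedge\bfnu^o(ya_2)\big).
\]
The first block sums to a closed form with class in $\calN$. The claim follows from \eqref{eqn:degenerate} and induction on $n$, applied to $\Omega\wedge\eta$.
\end{proof}

\begin{proposition}\label{prop:exact}
Let $\eta\in\calN^\perp$, and suppose that one of the following holds:
\begin{enumerate}[(A)]
\item $p>2n$;
\item for each $\varphi\in\calS$ there is a modular form $g$ of weight $\kappa$ and moderate growth with $\dbar g=\Xi_\eta(\varphi)$.
\end{enumerate}
Then $\eta\in\calR^\perp$.
\end{proposition}

\begin{proof}
We use induction on $n$. Both hypotheses pass to $\Omega\wedge\eta$ in genus $n-1$. For (B), restrict $g$ to the points $\diag(\mathbf u_1+i,\bftau_2)$ and average over $\mathbf u_1$. This selects the terms with $T_1=0$. By anisotropy and \eqref{eqn:degenerate}, the result is a primitive of $\Xi_{\Omega\wedge\eta}(\varphi(0,\cdot))$.

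By induction and \eqref{eqn:degenerate}, the singular Fourier coefficients of $\Xi_\eta(\varphi)$ vanish for all $\varphi\in\calS$. When $n=1$ this holds because $\lie g^o(0)=0$. Since $\calS$ is stable under $\rho$, each $\Xi_\eta(\varphi)$ is cuspidal. It has uniform moderate growth, being a theta integral, so it decays rapidly together with its derivatives. We may therefore integrate by parts on the Hilbert--Siegel modular variety.

By Lemma \ref{lem:fock}(iii), the form $f=\dbar^*\Xi_\eta(\varphi)$ is a multiple of $\eta(\sfL^*\calH\Theta_\KM)$. It is holomorphic, since the class of $\omega(T,\bfv,\varphi)$ does not depend on $\bfv$. Hence $\|f\|^2=(\Xi_\eta(\varphi),\dbar f)=0$. Also $\dbar\Xi_\eta(\varphi)=0$, by Lemma \ref{lem:variation}. So $\Xi_\eta(\varphi)$ is a square-integrable harmonic form.

In case (B) we get $\|\Xi_\eta(\varphi)\|^2=(g,f)=0$. In case (A), regard $\Xi_\eta(\varphi)$ as a form of top holomorphic degree and antiholomorphic degree one, with values in the line bundle of weight $\kappa-n-1>0$. This bundle is positive and the invariant metric is complete. The Bochner--Kodaira--Nakano inequality shows that the form vanishes.
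\end{proof}

Case (A) is Theorem \ref{thm:R}(i).

\begin{proof}[Proof of (b)$\Rightarrow$(c) in Theorem \ref{thm:main}]
Let $\eta\in W^\perp$. Subtract the identities \eqref{eqn:main} for two values of $\bfv$, and project to $\ChowBar n(X)$. Since $\ker\sfa$ is countable, the continuous function $k\,c_\eta(T,\bfv,\varphi)-\eta(c_g(T,\bfv))$ of $\bfv$ takes only countably many values. It is therefore constant, and so $k\,\Xi_\eta(\varphi)=\dbar\eta(g)$. As $\calS_\bbZ$ spans $\calS$, Proposition \ref{prop:exact} gives $\eta\in\calR^\perp$.
\end{proof}

\section{Reduction to divisors}\label{sec:div}

Fix an invertible $T_2\in\Sym_{n-1}(F)$, and let
\[
\iota\colon Y=\coprod_{\bfy\in\Gamma\backslash V_{T_2}^{n-1}}Y_\bfy\longrightarrow X,\qquad Y_\bfy=\Gamma_\bfy\backslash\bbD^+_y .
\]
This is empty unless $T_2>0$, and it is $X$ if $n=1$. Each $Y_\bfy$ is a connected Shimura variety of positive dimension for the space $\bfy^\perp$. The theory of canonical models makes $Y$ a disjoint union of smooth projective $E$-varieties. Only finitely many of these matter for a given $\varphi$, and by $\Pic(Y)$ we mean the direct sum of their Picard groups. By Hilbert's Theorem 90 it embeds in $\bigoplus_\bfy\Pic(Y_\bfy)$.

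The formula $(D,g)\mapsto(\iota_*D,\calH\iota_*g)$ defines a homomorphism $\iota_*\colon\ChowHat1(Y)\to\ChowBar n(X)$. A line bundle on $Y$ has a metric with harmonic curvature, which is unique up to a locally constant factor. We thus obtain a homomorphism
\[
j\colon\Pic(Y)\longrightarrow\ChowBar n(X)/\sfa(\calN).
\]

A matrix $T$ with lower right block $T_2$ is determined by
\[
r=T_2^{-1}T_{12}'\in F^{n-1}\qquad\text{and}\qquad m=T_1-r'T_2r\in F.
\]
For $\varphi\in\calS_\bbZ$, define a Schwartz function on $\bfy^\perp(\bbA_f)$ by $\varphi_{\bfy,r}(w)=\varphi(w+\bfy r,\bfy)$. Let $\widehat D(T,\bfv_1,\varphi)\in\ChowHat1(Y)$ be given on $Y_\bfy$ by the arithmetic special divisor $\widehat Z(m,\bfv_1,\varphi_{\bfy,r})$. Write $D(T,\varphi)\in\Pic(Y)$ for its underlying class and $\omega_Y(T,\bfv_1,\varphi)$ for its curvature. For $\bfv=\diag(\bfv_1,\bfv_2)$ with $v_2=a_2a_2'$, put
\begin{align*}
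\alpha(T,\bfv,\varphi)&=\calH\,\iota_*\sfG_Y\omega_Y(T,\bfv_1,\varphi),\\
\beta(T,\bfv,\varphi)&=\calH\sum_{\bfx\in V^n_T}\varphi(\bfx)\,\varphi^o_\KM(\sqrt{v_1}x_1)\wedge\lie g^o(ya_2).
\end{align*}

\begin{proposition}\label{prop:div}
For $\bfv=\diag(\bfv_1,\bfv_2)$ we have, in $\ChowBar n(X)/\sfa(\calN)$,
\[
\overline Z(T,\bfv,\varphi)=j\big(D(T,\varphi)\big)+\sfa\big(\alpha(T,\bfv,\varphi)\big)+\sfa\big(\beta(T,\bfv,\varphi)\big).
\]
Both $\alpha(T,\bfv,\varphi)$ and $\beta(T,\bfv,\varphi)$ lie in $\calR$.
\end{proposition}

\begin{proof}
By \eqref{eqn:split} on $Y$, the identity amounts to $\overline Z=\iota_*\widehat D+\sfa(\beta)$. If $m\ne0$, the underlying cycles are equal, and the identity is \eqref{eqn:star}.

If $m=0$, then $\bfx_1=\bfy r$ on $V^n_T$, and we must show that $c_\eta(T,\bfv,\varphi)=\eta(\beta)$ for $\eta\in\calN^\perp$. The calculation in Lemma \ref{lem:variation} shows that the two sides have the same derivative in $v_1$, because the additional terms $\nu^o(\sqrt{v_1}x_1)\delta_{\bbD_y^+}=\delta_{\bbD^+_y}$ contribute a class in $\calN$. By \eqref{eqn:linear} and \eqref{eqn:degenerate}, the left side equals $c_{\Omega\wedge\eta}(T_2,\bfv_2+\bfv_1rr',\varphi_r)$, where $\varphi_r(\bfy)=\varphi(\bfy r,\bfy)$. So both sides tend to $c_{\Omega\wedge\eta}(T_2,\bfv_2,\varphi_r)$ as $v_1\to0$. This proves the identity.

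In both cases we have seen that $\calH\lie g^o(T,\bfv,\varphi)-\beta$ is independent of $\bfv_2$ modulo $\calN$. So $\beta$ is independent of $\bfv_2$ modulo $\calR$. Replace $\bfv_2$ by $u\bfv_2$ and let $u\to\infty$. Since $y$ is linearly independent, $\lie g^o(\sqrt u\,ya_2)$ is the tail of a convergent integral, and so $\beta\to0$. Hence $\beta\in\calR$.

Now let $\eta\in\calR^\perp$. If $m=0$, then $\omega_Y$ is harmonic and $\alpha=0$. If $m\neq0$, let $g_Y$ be the Green function of $\widehat D$. By \eqref{eqn:star} and the last paragraph, $\eta(\iota_*g_Y)$ is independent of $\bfv_1$. The function $g_Y-\sfG_Y\omega_Y$ is independent of $\bfv_1$ up to locally constant functions, so $\eta(\alpha)$ is also independent of $\bfv_1$. For fixed $r$, the modular form
\[
f(\bftau_1)=\sum_m\eta(\alpha)\,e(m\bftau_1)=\sum_\bfy\int_{Y_\bfy}\sfG_Y\Theta_\KM(\bftau_1,\varphi_{\bfy,r})\ \iota^*\eta
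\]
is therefore holomorphic. By Lemma \ref{lem:fock}(iii) in genus one, $f=\dbar^*\Psi$, where $\Psi$ is a constant multiple of $\sum_\bfy\int_{Y_\bfy}\mathbb G_Y\Xi(\varphi_{\bfy,r})\,\iota^*\eta$. For every Schwartz function, the constant term of $\Xi$ is constant on $Y_\bfy$, and so is killed by $\mathbb G_Y$. Thus $\Psi$ is cuspidal, and $\|f\|^2=(\Psi,\dbar f)=0$. This proves that $\alpha\in\calR$.
\end{proof}

\section{Modularity I: convergence}\label{sec:I}

In this section we fix a form $\eta\in\calN^\perp$ and a group homomorphism
\[
\lambda\colon\ChowBar n(X)\to\bbC\qquad\text{such that }\lambda\circ\sfa=\eta\text{ on }\calR .
\]
Put $c(T,\bfv,\varphi)=\lambda(\overline Z(T,\bfv,\varphi))$. Extend this linearly to $\calS$, and then to all Schwartz functions by averaging over $K$.

\begin{theorem}\label{thm:converge}
The series $\phi_\lambda(\bftau,\varphi)=\sum_Tc(T,\bfv,\varphi)q^T$ converges absolutely. It is a smooth modular family of weight $\kappa$ and moderate growth, and $\dbar\phi_\lambda=\Xi_\eta$ on $\calS$.
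\end{theorem}

The coefficient $c(T,\bfv,\varphi)$ depends only on the restriction of $\varphi$ to $V_T^n(\bbA_f)$. Together with \eqref{eqn:linear}, this shows that $\phi_\lambda$ formally satisfies \eqref{eqn:family} for the Siegel parabolic, just as for a classical theta series. We next consider the subgroup $\widetilde\SL_2(F)$ that acts on the first variable.

\begin{lemma}\label{lem:FJ}
For all $T_2$ and $\bfv_2$, the series
\[
f(\bftau_1,\varphi)=\sum_{T=\psm{*&*\\ *&T_2}}c\big(T,\diag(\bfv_1,\bfv_2),\varphi\big)\,e(T_1\bftau_1)
\]
is a modular family of weight $\kappa$ for $\widetilde\SL_2(F)$.
\end{lemma}

\begin{proof}
If $T_2$ is singular, then \eqref{eqn:linear} and \eqref{eqn:degenerate} reduce the claim to genus $n-1$, with the pair $(\lambda(\widehat\omega\,\cdot\,),\Omega\wedge\eta)$. Otherwise, Proposition \ref{prop:div} gives
\[
c=\lambda(j(D))+\eta(\alpha)+\eta(\beta).
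\]
Write $\varphi(\cdot,\bfy)$ as a sum of tensors for the decomposition $V=\bfy^\perp\oplus\mathrm{span}(\bfy)$. Since $T_1=m+r'T_2r$, the first term sums to products of the series of special divisors on $Y_\bfy$ with theta series of $\mathrm{span}(\bfy)$. So does the second, with $\sfG_Y\Theta_\KM$ in place of the series of divisors. The third sums to $\eta\big(\sum_\bfy\Theta_\KM(\bftau_1,\varphi(\cdot,\bfy))\wedge\lie g^o(ya_2)\big)$, which converges by \cite[Theorem 5.1]{Sankaran}. All three are modular by \S\ref{sec:forms}.
\end{proof}

\subsection{The non-holomorphic part}
For $T\ge0$, choose $\bfv_T>0$ with $T\bfv_TT=T$, and put $b(T,\varphi)=c(T,\bfv_T,\varphi)$. This does not depend on the choice. For other $T$ put $b(T,\varphi)=0$. Then
\[
b(\gamma'T\gamma,\varphi)=b(T,\varphi(\,\cdot\,\gamma))\qquad(\gamma\in\GL_n(F)).
\]
Let $\varepsilon=c-b$, and fix a $K$-stable even lattice $L\subset V$.

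\begin{lemma}\label{lem:error}
If $N\ge1$ and $\varphi$ is supported in $N^{-1}\widehat L^n$, then
\[
\sum_T|\varepsilon(T,\bfv,\varphi)q^T|\le C\,(N\|\bfv\|)^A\sup|\varphi| ,
\]
and the sum converges locally uniformly.
\end{lemma}

\begin{proof}
We may assume that $\sup|\varphi|\le1$, and we let $z$ range over a compact fundamental set. The matrices $T$ that occur have denominator $O(N^2)$. By taking norms to $\bbQ$, we see that the non-zero eigenvalues of $\sigma_1(T)$ have absolute value at least $(2N(1+|T|))^{-A}$.

Let $T\ge0$, so that $\varepsilon=c_\eta(T,\bfv,\varphi)-c_\eta(T,\bfv_T,\varphi)$. We can take $\|\bfv_T\|\le(2N(1+|T|))^A$. Put $Q=\max(\|\bfv\|,\|\bfv_T\|)$ and integrate \eqref{eqn:variation} along the segment from $\bfv_T$ to $\bfv$. This gives
\[
|\varepsilon|\ll Q^A\sup_z\sum_{\bfx\in V_T^n\cap N^{-1}L^n}(1+|\bfx|)^Ae^{-R(x,z)/Q}.
\]
On $V^n_T$ we have $|\bfx|^2\ll|T|+R(x,z)$. Counting lattice points, we get $|\varepsilon|\ll(NQ(1+|T|))^A$. Now sum over $T\ge0$, using $|q^T|\le e^{-|T|/(C\|\bfv\|)}$.

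Let $T\not\ge0$, so that $\varepsilon=c_\eta(T,\bfv,\varphi)$. If $\bfx\in V_T^n$, then $\sigma_1(T)$ has a negative eigenvalue, and so $R(x,z)\ge(2N(1+|T|))^{-A}$. The integral defining $\lie g^o$ then gives
\[
|\lie g^o(xa)q^T|\ll\big(N\|\bfv\|(1+|\bfx|)\big)^Ae^{-2\pi R(xa,z)}|q^T|.
\]
The product of the last two factors is at most $e^{-|\bfx|^2/(C\|\bfv\|)}$. Now sum over $\bfx\in N^{-1}L^n$.
\end{proof}

\subsection{Reduction theory}
Let $\Lambda\subset F^n$ be an $\calO$-lattice and $\mu\in\Hom_\calO(\Lambda,L^*/L)$. Let $\varphi_{\Lambda,\mu}$ be the characteristic function of the set of $\bfx\in V(\bbA_f)^n$ with $\bfx\xi\in\mu(\xi)+\widehat L$ for all $\xi\in\Lambda$. The span of the $\varphi_{\calO^n,\mu}$ is stable under the inverse image of $\Sp_n(\widehat\calO)$. By the Iwasawa decomposition, it follows that:
\begin{equation}\label{eqn:iwasawa}
\parbox{0.82\textwidth}{each $\rho(\gamma)\varphi_{\Lambda,\mu}$ is a linear combination of functions $\varphi_{\tilde\Lambda,\tilde\mu}$, multiplied by a unitary character of $T(\bfx)$.}
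\end{equation}

A \emph{triple} $(\Lambda,T,\mu)$ consists of such a pair and a matrix $T\ge0$ whose values on $\Lambda\times\Lambda$ lie in the fractional ideal generated by $\langle L^*,L^*\rangle$. Without this integrality condition, $\varphi_{\Lambda,\mu}$ vanishes on $V_T^n(\bbA_f)$. The group $\GL_n(F)$ acts on triples and preserves $b(T,\varphi_{\Lambda,\mu})$. Let $\Delta(\Lambda,T)$ be the discriminant of the $\bbZ$-lattice $\Lambda/(\Lambda\cap\ker T)$ for the form $\Tr(\xi'T\xi)$.

\begin{lemma}\label{lem:reduction}
There is an integer $N_1$ such that every triple with $\Delta(\Lambda,T)\le D$, where $D\ge1$, is equivalent to one with
\[
\calO^n\subset\Lambda\subset N_1^{-1}\calO^n,\qquad|T|\ll D,\qquad\Delta(\calO^{n-1},T_2)\ll D^{1-1/n}.
\]
In particular, there are only finitely many classes of triples with $\Delta\le D$.
\end{lemma}

\begin{proof}
Let $s$ be the rank of $T$. In $\Lambda/(\Lambda\cap\ker T)$ choose $e_s,\dots,e_1$ in turn, each a shortest vector outside the $F$-span of those already chosen. The successive minima of this $\bbZ$-lattice are comparable to the lengths $|e_i|$, each repeated $d$ times. Minkowski's second theorem gives $\prod|e_i|^{2d}\asymp\Delta$. By Hadamard's inequality, $\sum\calO e_i$ has bounded index.

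Lift the $e_i$ to $\Lambda$, and adjoin a basis of a free submodule of bounded index in $\Lambda\cap\ker T$. We have $|e_1|\ge\dots\ge|e_s|\gg1$ by integrality. The bounds follow on taking these vectors as a basis of $F^n$.
\end{proof}

\subsection{Growth of the coefficients}
Let $M(D)$ be the maximum of $|b(T,\varphi_{\Lambda,\mu})|$ over all triples with $\Delta(\Lambda,T)\le D$.

\begin{proposition}\label{prop:growth}
We have $M(D)\ll D^A$.
\end{proposition}

\begin{proof}
It suffices to prove that, for large $D$,
\begin{equation}\label{eqn:recursion}
M(D)\le D^A\big(1+M(D^{1-1/(2n)})\big),
\end{equation}
since on iteration the exponents form a convergent geometric series. Take a triple as in Lemma \ref{lem:reduction}. Then $\varphi=\varphi_{\Lambda,\mu}$ lies in a fixed finite set. Apply Lemma \ref{lem:FJ} to the block $T_2$ and to $\bfv_2=D^{-1}1_{n-1}$. Write $f=f^++f^-$ according to $c=b+\varepsilon$. Thus
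\[
f^+(\bftau_1,\psi)=\sum_{t\ge0}s(t,\psi)e(t\bftau_1),\qquad s(t,\psi)=\sum_{\tilde T=\psm{t&*\\ *&T_2}}b(\tilde T,\psi).
\]
This series converges everywhere, by Lemmas \ref{lem:FJ} and \ref{lem:error}.

\emph{Step 1: isolating $T$.} For an integer $N$ and $u\in N^{-1}\calO^{n-1}$, let $\varphi^u$ be the image of $\varphi$ under translation by $\psm{0&u'\\u&0}$ in the Weil representation. There are finitely many such functions, and $b(\tilde T,\varphi^u)=e(-2\tilde T_{12}u)\,b(\tilde T,\varphi)$. The matrices $\tilde T\ge0$ with the same diagonal blocks as $T$ satisfy $|\tilde T|\ll D$. For a suitable $N\asymp D$, they therefore define distinct characters of $u$. By orthogonality,
\begin{equation}\label{eqn:isolate}
|b(T,\varphi)|\le\max_u|s(T_1,\varphi^u)|.
\end{equation}

\emph{Step 2: a finite family.} Choose $y_0>0$ and a finite union $\calG$ of cosets $\gamma_i\widetilde\SL_2(\calO)$ in $\widetilde\SL_2(F)$, containing $1$, with the following property. Each point of $\bbH_1^d$ is moved by some element of $\calG$ into the region $\lie S$ where all imaginary parts are at least $y_0$. Let $\Psi$ be the finite set of all $\rho(\gamma)\varphi^u$ with $\gamma\in\calG$.

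Conjugation by $\gamma$ takes the translation in Step 1 to an element of the Heisenberg group, and this group lies in the Siegel parabolic. Up to a factor of absolute value one that depends only on $T(\bfx)$, each $\psi\in\Psi$ is therefore of the form
\[
(\bfx_1,\bfy)\longmapsto(\rho(\gamma)\varphi)(\bfx_1+\bfy\xi,\bfy).
\]
Here $\xi\in F^{n-1}$ has denominator $O(N)$, and $\rho(\gamma)\varphi$ lies in a fixed finite set. So $\psi$ is bounded, and the exponents $t$ in $f^+(\cdot,\psi)$ have a common denominator $O(D^2)$. As $\Tr(T_2\bfv_2)\ll1$, Lemma \ref{lem:error} gives
\begin{equation}\label{eqn:fminus}
|f^-(\bftau_1,\psi)|\ll(D\|\bfv_1\|)^A.
\end{equation}

The substitution $\bfx_1\mapsto\bfx_1+\bfy\xi$ changes neither $T_2$ nor the norm of the component of $\bfx_1$ orthogonal to $\bfy$. For the terms of $s(t,\psi)$, that norm is at most $t$. By \eqref{eqn:iwasawa}, each such term is a bounded combination of coefficients of triples with
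\[
\Delta\ll(1+\Tr t)^d\,\Delta(\calO^{n-1},T_2)\ll(1+\Tr t)^dD^{1-1/n}.
\]
For any fixed $C_1$ and large $D$, we conclude that
\begin{equation}\label{eqn:head}
\sum_{\Tr t\le C_1\log D}|s(t,\psi)|\le D^AM(D^{1-1/(2n)}).
\end{equation}

\emph{Step 3: the Sturm bound.} Let $S=\max_{\psi\in\Psi}\sup_{\lie S}|f^+(\cdot,\psi)|$, which is finite. Let $\psi=\rho(\gamma_0)\varphi^u\in\Psi$, and let $\bftau_1$ have all imaginary parts equal to $\delta\le1$. Choose $\gamma\in\calG$ with $\gamma\gamma_0^{-1}\bftau_1\in\lie S$. The matrix $\gamma\gamma_0^{-1}$ has bounded denominators, so its automorphy factor of weight one at $\bftau_1$ has absolute value $\gg\delta^d$. The imaginary parts of the new point are thus $O(\delta^{-d})$. Modularity and \eqref{eqn:fminus} give
\[
|f^+(\bftau_1,\psi)|\ll\delta^{-A}(S+D^A).
\]
Taking Fourier coefficients with $\delta=(1+\Tr t)^{-1}$, we find
\begin{equation}\label{eqn:hecke}
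|s(t,\psi)|\ll(1+\Tr t)^A(S+D^A).
\end{equation}
On $\lie S$, the terms of $f^+$ with $\Tr t>B$ therefore contribute $O\big(D^{2d}e^{-\pi y_0B}(S+D^A)\big)$. If $B=C_1\log D$ with $C_1$ large, this is at most $(S+D^A)/2$. By \eqref{eqn:head}, it follows that $S\le D^A(1+M(D^{1-1/(2n)}))$. Now \eqref{eqn:isolate} and \eqref{eqn:hecke} give \eqref{eqn:recursion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converge}]
Any $\varphi$ is a combination of functions $\varphi_{\calO^n,\mu}$ for a suitable $L$. By Proposition \ref{prop:growth}, $b(T,\varphi)$ grows polynomially in $T$. With Lemma \ref{lem:error}, this gives locally uniform absolute convergence and moderate growth. Lemma \ref{lem:variation} gives $\dbar\phi_\lambda=\Xi_\eta$ in the sense of distributions, so $\phi_\lambda$ is smooth.

By Lemma \ref{lem:FJ}, the law \eqref{eqn:family} holds for $\gamma\in\widetilde\SL_2(F)$ at block diagonal points. It holds everywhere for the Siegel parabolic, and hence for the rational Heisenberg group, which $\widetilde\SL_2(F)$ normalizes. The Heisenberg translates of the block diagonal points are dense. So \eqref{eqn:family} holds everywhere for $\widetilde\SL_2(F)$. This group and the Siegel parabolic generate $\widetilde\Sp_n(F)$.
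\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R}(ii)]
Suppose that $\eta$ vanishes on $\ker\sfa$. Then $\eta\in\calN^\perp$, and $\eta$ defines a homomorphism $\sfa(\sfH)\to\bbC$. This extends to a homomorphism $\lambda$ on $\ChowBar n(X)$, as $\bbC$ is divisible. Theorem \ref{thm:converge} and Proposition \ref{prop:exact}(B) show that $\eta\in\calR^\perp$. Hence $\calR$ lies in the span of $\ker\sfa$.

In particular, $\sfa(\calR)$ vanishes in $\ChowHat n_\bbC(X)$. By Theorem \ref{thm:converge} with $\eta=0$, every linear functional on that group sends $\sum_T\overline Z(T,\bfv,\varphi)q^T$ to a holomorphic modular family. For fixed $\varphi$, the resulting forms lie in a finite-dimensional space, so the coefficients span a finite-dimensional space. By \eqref{eqn:split}, $\widehat\phi_n$ is the sum of this series and $\sfa(\sfG\Theta_\KM)$.
\end{proof}

\section{Modularity II: integer coefficients}\label{sec:II}

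The image of $\overline Z(T,\bfv,\varphi)$ in $\ChowBar n(X)/\sfa(\calR)$ does not depend on $\bfv$. We denote it by $\overline Z(T,\varphi)$. The following result contains Theorem \ref{thm:fg}.

\begin{theorem}\label{thm:fg-arith}
Under the hypotheses of Theorem \ref{thm:fg}, the classes $\overline Z(T,\varphi_{\Lambda,\mu})$ of all triples generate a finitely generated group.
\end{theorem}

\subsection{A uniform Sturm bound}
Fix a fractional ideal $\lie c$. Let $\Gamma_{\lie c}$ be the group of matrices in $\SL_2(F)$ with entries in $\psm{\calO&\lie c^2\\\lie c^{-2}&\calO}$. Let $\calV\subset\overline\bbQ$ be a valuation ring of residue characteristic $\ell>0$. The next lemma counts leading exponents, in the manner of Okounkov \cite{Okounkov}.

\begin{lemma}\label{lem:levelone}
There is a constant $C$, depending only on $F$ and $\lie c$, with the following property. Let $f$ be a holomorphic modular form for $\Gamma_{\lie c}$ of integral weight $k\ge1$, with coefficients in $\calV$ and non-zero reduction. Then $f$ has a unit coefficient at some $t$ with $\Tr t\le Ck$.
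\end{lemma}

\begin{proof}
Choose a total order on the additive group $F$ that refines the order by trace. Leading exponents of reductions then add under multiplication.

Choose $u_1,\dots,u_d\in F$ whose squares $t_i$ form a $\bbQ$-basis of $F$. Divide them by a suitable integer, so that $u_i$ is the unique shortest vector in $u_i+\calO$, and so that all exponents of forms for $\Gamma_{\lie c}$ lie in $\sum\bbZ t_i$. Put $u_0=t_0=0$ and
\[
\theta_i=\sum_{u\in u_i+\calO}q^{u^2}\qquad(0\le i\le d).
\]
These are forms of weight $1/2$ for a fixed congruence subgroup of $\Gamma_{\lie c}$, with a common multiplier. The leading term of $\theta_i$ is $q^{t_i}$, with coefficient one.

Let $t=\sum c_it_i$ be the leading exponent of the reduction of $f$, and let $c=\max|c_i|$. We may assume that $c\ge1$. Consider the products
\[
f^s\theta_0^{b_0}\theta_1^{b_1}\cdots\theta_d^{b_d},\qquad0\le s\le c/k,\quad0\le b_1,\dots,b_d<c,
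\]
where $b_0$ is chosen to make the weight $(d+1)c$. Their reductions have the distinct leading exponents $st+\sum b_it_i$, so they are linearly independent. There are at least $c^{d+1}/k$ of them, in a space of dimension $O(c^d)$. Hence $c\ll k$.
\end{proof}

To allow arbitrary level we use Sturm's norm argument \cite{Sturm}. The Weil representation is not $\ell$-integral when $\ell$ divides the level, so we first cancel its $\ell$-part with a theta series.

\begin{lemma}\label{lem:sturm}
Given $\lie c$ and $k_0$, there is a constant $B$ with the following property. Let $M$ be an even lattice in a non-degenerate quadratic space $U$ of dimension at most $k_0$. Let $(h_\mu)$, for $\mu\in\lie c^{-1}M^*/\lie c^{-1}M$, be a holomorphic vector-valued modular form of weight at most $k_0$ for the Weil representation of $\widetilde\Gamma_{\lie c}$. Suppose that its coefficients lie in a free abelian group of finite rank. Then the coefficients with $\Tr t\le B$ generate the same subgroup as all the coefficients.
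\end{lemma}

\begin{proof}
Suppose not. Then there are a prime $\ell$ and a homomorphism from the larger subgroup onto $\bbZ$ that maps the smaller one into $\ell\bbZ$. We may thus assume that $h$ has integer coefficients, that those with $\Tr t\le B$ are divisible by $\ell$, and that $h\not\equiv0\pmod\ell$.

By weak approximation, choose a totally positive definite space $U_1$ whose completion at $\ell$ is $U_\ell$ with the form negated. The function
\[
\psi_\ell=\sum_{\mu\in\lie c^{-1}M_\ell^*/\lie c^{-1}M_\ell}1_\mu\otimes1_\mu
\]
on $(U\oplus U_1)_\ell$ is fixed by $\Gamma_{\lie c}$, since the two Weil representations are dual. Consider the functions $\psi=\psi_\ell\otimes\psi^\ell$, where $\psi^\ell$ is a $\calV$-valued Schwartz function away from $\ell$ which, in the variable in $U$, is a function on the prime-to-$\ell$ part of $\lie c^{-1}M^*/\lie c^{-1}M$. Away from $\ell$, the formulas for the Weil representation involve only roots of unity and volumes that are units in $\calV$. So $\Gamma_{\lie c}$ preserves this set of functions, and it acts with finite orbits.

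Pair such a $\psi$ with the product of $h$ and the theta series of $U_1$. This gives a scalar form $f_\psi$ of integral weight $k\le2k_0$ with coefficients in $\calV$. Its reduction has no terms with $\Tr t\le B$.

Some $f_\psi$ has non-zero reduction. Indeed, choose $\mu$ with $h_\mu\not\equiv0$, and a vector $w\in U_1$ that lies in the $\ell$-part of the coset $\mu$. Let $\psi^\ell$ be the characteristic function of the product of the prime-to-$\ell$ part of $\mu$ with a small neighbourhood of $w$. As the neighbourhood shrinks, all other vectors of $U_1$ that contribute become long. So $f_\psi$ agrees with $q^{\langle w,w\rangle}h_\mu$ to arbitrarily high order.

Let $\psi_1,\dots,\psi_s$ be the orbit of this $\psi$, on which $\Gamma_{\lie c}$ acts through a finite group $Q$. The residue field of $\calV$ is infinite. We can therefore choose $\xi_i\in\calV$ such that $\sum_i\xi_if_{\gamma\psi_i}$ has non-zero reduction for every $\gamma\in Q$. The product of these forms over $\gamma\in Q$ has weight $k|Q|$ for $\Gamma_{\lie c}$. Its reduction is non-zero and has no terms with $\Tr t\le B|Q|$. This contradicts Lemma \ref{lem:levelone} if $B\ge2Ck_0$.
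\end{proof}

\subsection{Removing torsion from Picard groups}
The sum of eight squares is split at every finite place of $F$. It therefore contains a totally positive definite even lattice $L_0=L_0^*$ which is locally, up to scaling the form, a sum of four hyperbolic planes.

Let $M$ be an even lattice of signature $(p_1,2)$ at $\sigma_1$, with $p_1\ge1$, and positive definite at the other real places. Put $M^\sharp=M\oplus L_0$, and let $\bbD^\sharp$ be its connected symmetric domain. Let $\Gamma^\sharp$ be the group of elements of $\SO(M^\sharp)$ that have trivial spinor norm and act trivially on $M^*/M$. Let $P^\sharp$ be the Picard group of the complex algebraic stack $[\Gamma^\sharp\backslash\bbD^\sharp]$. For $F=\bbQ$, the first assertion below is contained in \cite{GHS}.

\begin{lemma}\label{lem:perfect}
The group $\Gamma^\sharp$ is perfect, and $P^\sharp$ is free of finite rank.
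\end{lemma}

\begin{proof}
The group $\Spin(M^\sharp\otimes F)$ has at least eleven variables and real rank two, so its congruence kernel is central \cite{Kneser}. Its group of points at $\sigma_1$ is not simply connected, so its metaplectic kernel is trivial \cite{PR}. Hence the congruence kernel is trivial. By strong approximation, the inverse image of $\Gamma^\sharp$ in this group has profinite completion $\prod_vK_v^\sharp$. Here $K^\sharp_v$ consists of the local elements that preserve $M_v^\sharp$ and act trivially on $M_v^*/M_v$. Since $\Gamma^\sharp$ is finitely generated, it suffices to show that every character $\chi$ of $K^\sharp_v$ is trivial.

Let $e_i,f_i$, for $1\le i\le4$, be a hyperbolic basis of $L_{0,v}$. Consider the Eichler transvections $t(e_1,w)$ and $t(f_1,w)$, for $w\in M^\sharp_v$ orthogonal to $e_1$ and $f_1$, lifted to unipotent elements of the spin group. We claim that these and $\Spin_8(\calO_v)$ generate $K_v^\sharp$.

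If $M_v=0$ this is clear. Otherwise, let $\gamma\in K_v^\sharp$ and choose a primitive anisotropic vector $u\in M_v^*$. The vectors $u$ and $\gamma u$ are primitive in the dual of $M_v^\sharp$, have the same norm, and are congruent modulo $M_v^\sharp$. By Eichler's criterion, a product $t$ of transvections sends $\gamma u$ to $u$; see \cite[Proposition 3.3]{GHS}, whose proof applies over any Euclidean domain. Then $t\gamma$ lies in the analogous group for $M_v\cap u^\perp$. The claim follows by induction on the rank.

Now $\chi$ is trivial on the perfect group $\Spin_8(\calO_v)$. The map $w\mapsto\chi(t(e_1,w))$ is a character, trivial on the $e_i$ and $f_i$ with $i\ge2$ and on their multiples. It is invariant under the transvections $t(e_2,w)$ with $w\in M_v$. Since $t(e_2,w)f_2\equiv f_2+w$ modulo $\calO_ve_2$, it is also trivial on $M_v$. The same applies to $f_1$, so $\chi=1$.

A torsion element of $P^\sharp$ comes from a character of $\Gamma^\sharp$, so $P^\sharp$ is torsion-free. It therefore embeds in the Picard group of a neat finite cover. That cover has first Betti number zero by property (T), so its Picard group is finitely generated.
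\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:fg-arith}]
By \eqref{eqn:degenerate} and induction on $n$, the triples with singular $T$ generate a finitely generated group. By Lemma \ref{lem:reduction}, it then suffices to prove the following. If $T>0$ and $D=\Delta(\Lambda,T)$ is large, then the class of $(\Lambda,T,\mu)$ is an integer combination of classes of triples that are singular or have $\Delta\le D/2$.

Put the triple in the form given by Lemma \ref{lem:reduction}. After adding to $e_1$ a combination of the other basis vectors, we have $\Lambda=\lie ce_1\oplus\Lambda_2$. Here $\lie c$ belongs to a fixed finite set of ideals, and $\Delta(\Lambda_2,T_2)\ll D^{1-1/n}$. Keep the restriction $\mu_2$ of $\mu$ to $\Lambda_2$ fixed. For $\mu_1\in\lie c^{-1}L^*/\lie c^{-1}L$, put $\varphi^{\mu_1}=1_{\mu_1}\otimes\varphi_{\Lambda_2,\mu_2}$. These are the functions $\varphi_{\Lambda,\tilde\mu}$ with $\tilde\mu$ extending $\mu_2$.

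We use the notation of Section \ref{sec:div}, keeping only the finitely many $\bfy$ modulo $\Gamma$ in the support of $\varphi_{\Lambda_2,\mu_2}$. Choose an integer $N_0\ge1$ with $N_0L^*\subset L$. Let $P$ be the lattice $N_0\Lambda_2$ with the form $-T_2$. It is even, since $\bfy P\subset L$. (If there is no such $\bfy$, the class is zero.) The function $\varphi^{\mu_1}_{\bfy,r}$ vanishes unless $r\in\lie c^{-1}P^*$, and depends only on $r$ modulo $\lie c^{-1}P$. Define
\[
h_{\mu_1,r}=\sum_{m\ge0}\big(Z(m,\varphi^{\mu_1}_{\bfy,r})\big)_\bfy\,q^m ,
\]
a series with coefficients in $\bigoplus_\bfy\Pic(Y_\bfy)$. Its coefficients are the classes $D(\tilde T,\varphi^{\mu_1})$ for $\tilde T=\psm{*&*\\ *&T_2}$. Up to a constant, the map $1_{\mu_1}\otimes1_r\mapsto\varphi^{\mu_1}_{\bfy,r}$ is contraction of the Weil representation of $\mathrm{span}(\bfy)$ with its dual. It therefore intertwines the Weil representations attached to $L\oplus P$ and $\bfy^\perp$.

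Let $M_\bfy=L\cap\bfy^\perp$. Its dual is the projection of $L^*$, so $\Gamma_\bfy$ acts trivially on $M_\bfy^*/M_\bfy$. By hypothesis, $\Gamma_\bfy$ has trivial spinor norm. Hence it lies in the group $\Gamma^\sharp_\bfy$ attached to $M_\bfy$, and there is a restriction map $P_\bfy^\sharp\to\Pic(Y_\bfy)$. The function $\varphi^{\mu_1}_{\bfy,r}\otimes1_{\lie c^{-1}L_0}$ is $\Gamma_\bfy^\sharp$-invariant. Let $h^\sharp_{\mu_1,r}$ be the resulting series of special divisors, with coefficients in $\bigoplus_\bfy P^\sharp_\bfy$.

By \S\ref{sec:forms}, $h^\sharp$ is a modular form for the Weil representation of $L\oplus P\oplus L_0$. Its weight and the rank of this lattice are bounded in terms of $p$. By Lemmas \ref{lem:sturm} and \ref{lem:perfect}, all its coefficients are integer combinations of those with $\Tr m\le B$, where $B$ does not depend on the triple.

The restriction of $h^\sharp$ is $h\theta$, where $\theta=\sum_{w\in\lie c^{-1}L_0}q^{\langle w,w\rangle}$. Indeed, the divisor of a vector $(u,w)$ is the zero locus of the section of $\calE^\vee$ that this vector defines. If $u\ne0$, it restricts to the divisor of $u$. If $u=0$, the section identifies the line bundle of the divisor with $\calE^\vee$, and it does so $\Gamma_\bfy$-equivariantly because $\Gamma_\bfy$ fixes $w$.

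The series $\theta$ has constant term $1$, so it is invertible as a formal series over $\bbZ$. Hence every coefficient of $h$ is an integer combination of the coefficients of $h$ with $\Tr m\le B$. These relations hold in $\Pic(Y)$. Apply $j$ and Proposition \ref{prop:div}. We find that $\overline Z(T,\varphi_{\Lambda,\mu})$ is an integer combination of classes $\overline Z(\tilde T,\varphi^{\mu_1})$ with $\Tr m\le B$. Each such $\tilde T$ is singular, or else satisfies
\[
\Delta(\Lambda,\tilde T)\ll\Delta(\Lambda_2,T_2)\ll D^{1-1/n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (a)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(c) was proved in Section \ref{sec:vary}. It remains to prove (a) for $W=\calR$.

Choose a $K$-stable even lattice $L$ such that $\varphi$ is a function on $(L^*/L)^n$. Choose an open normal subgroup $K_1\subset K$ satisfying the hypotheses of Theorem \ref{thm:fg}, and let $X_1\subset X_{K_1}$ be the preimage of $X$. Pushforward along the \'etale map $X_1\to X$ commutes with $\calH$. It sends special cycles and Green currents to those attached to the $K$-average of their Schwartz function, multiplied by the degree $k_1$. So it maps the space $\calR$ of $X_1$ into that of $X$. By Theorem \ref{thm:fg-arith}, the classes $k_1\overline Z(T,\varphi)$ generate a finitely generated group.

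For a suitable multiple $k$ of $k_1$, the classes $k\overline Z(T,\varphi)$ therefore generate a free abelian group of finite rank. Lift a basis of it to classes $\widehat Z_i\in\ChowBar n(X)$. The coordinate functions extend to homomorphisms $\lambda_i\colon\ChowBar n(X)/\sfa(\calR)\to\bbC$. By Theorem \ref{thm:converge} with $\eta=0$, each $f_i=k\phi_{\lambda_i}(\cdot,\varphi)$ is a holomorphic modular form, and its coefficients are integers. By \eqref{eqn:split}, the identity \eqref{eqn:main} holds with $g=k\,\sfG\Theta_\KM(\cdot,\varphi)$.
\end{proof}

\section{The obstruction in the middle dimension}

Suppose now that $p=2n-2$ and $X=X_K$. Let $\sfH^+$ be the subspace of $\sfH$ on which the involution $[z,h]\mapsto[\overline z,h]$ acts by $(-1)^{n-1}$. For a representation $\pi_f$ of $\SO(V)(\bbA_f)$, we write $[\pi_f]$ for the isotypic part under the Hecke algebra.

\begin{theorem}\label{thm:middle}
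Let $\pi_f$ be an irreducible representation of $\SO(V)(\bbA_f)$ such that:
\begin{enumerate}[(1)]
\item $\pi_f$ occurs in $H^i(X(\bbC),\bbC)$ for $i=p$ and for no other $i$;
\item its partial standard $L$-function does not vanish at $s=1$;
\item at some finite place $v_0$, the space $V$ is split and $\pi_{v_0}$ is a subquotient of the principal series induced from $n$ non-trivial characters of $F_{v_0}^\times$.
\end{enumerate}
Then $\calR_\bbC$ contains $\sfH_\bbC^+[\pi_f]$, which has half the dimension of $\sfH_\bbC[\pi_f]$.
\end{theorem}

\begin{proof}
We use the conservation relation \cite{SZ}. Let $\pi_v$ be an irreducible representation of $\Or(V_v)$, and let $n(\pi_v)$ be the least $i$ for which its theta lift to $\Sp_i$ is non-zero. The relation states that
\begin{equation}\label{eqn:conservation}
n(\pi_v)+n(\pi_v\otimes\det)=2n.
\end{equation}

\emph{Step 1: the place $\sigma_1$.} Put $l=n-1=p/2$. By \cite{VZ}, exactly two unitary representations of $\SO_0(p,2)$ have cohomology only in degree $p$ and of type $(l,l)$. They are discrete series, and each has one-dimensional cohomology. Their $K$-types have highest weights of the form
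\[
(2+b_1,\dots,2+b_{l-1},\pm(2+b_l);\,b_0),\qquad b_1,\dots,b_l\ge0,
\]
where, with $b=b_1+\dots+b_l$, we have $|b_0|\le b$ and $b_0\equiv b\pmod2$. Their sum is an irreducible representation $\pi_\infty$ of $\SO(p,2)$. By Frobenius reciprocity it contributes one line to each eigenspace of the involution. With (1) and Matsushima's formula, this proves the statement about dimensions.

Let $\tilde\pi_\infty$ be the extension of $\pi_\infty$ to $\Or(p,2)$ with lowest $K$-type $\varsigma=[2^l]\boxtimes1$. The other extension $\tilde\pi_\infty\otimes\det$ has lowest $K$-type $[2^l]\boxtimes\det$. This type has degree $2l+2$ in the sense of \cite{Howe}, and by the list above no $K$-type of $\tilde\pi_\infty\otimes\det$ has smaller degree. It occurs in the joint harmonics for $\Sp_i$ only when $i\ge l+2$; see \cite[Proposition 4]{Paul}. By \cite{Howe}, if a representation occurs in the theta correspondence, then its $K$-types of minimal degree occur in the joint harmonics. Thus $\tilde\pi_\infty\otimes\det$, which is self-dual, does not occur with $\Sp_n$.

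\emph{Step 2: a vanishing theta lift.} Suppose the theorem fails. The space $\calR$ is stable under the Hecke algebra and the involution. So there is an irreducible automorphic subrepresentation $\pi$ of $\SO(V)$, with finite part $\pi_f^\vee$ and component $\pi_\infty$ at $\sigma_1$, whose classes $\eta\in\sfH_\bbC^+$ all lie in $\calR^\perp$. For these, $\Xi_\eta(\varphi)=0$ for all $\varphi\in\calS$. We claim that the theta lift of $\pi$ to $\Sp_n$ vanishes.

Let $\calP$ be the Fock space at $\sigma_1$. Fix a vector in $\pi_f^\vee$ and a function $\varphi$, and use Gaussians at the other real places. The theta integral is then an $\SO(p,2)$-invariant map $I$ from $\calP\otimes\pi_\infty$ to automorphic forms. By Step 1, it is $\Or(p,2)$-invariant on $\calP\otimes\tilde\pi_\infty$.

Let $\calP_\varsigma$ be the $\varsigma$-isotypic part of $\calP$, and $\calP_\varsigma^0$ its subspace of lowest degree $2l$. By the theory of harmonic polynomials \cite{Howe}, $\calP_\varsigma^0$ is irreducible under $\Or(p)\times\widetilde U(n)$. It generates $\calP_\varsigma$ over the quadratic invariants of $\Or(p)\times\Or(2)$. These invariants are the leading terms of elements of $\lie{sp}_n$, so $\calP_\varsigma^0$ also generates $\calP_\varsigma$ under $\lie{sp}_n$.

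The components of $\bfnu_{11}$ are the products of two $l\times l$ minors of the matrix $(w_{\alpha i})_{\alpha\le p,\,i\ge2}$. They span the representation of $\GL_p$ with highest weight $(2^l)$, which contains $[2^l]$. Since $[2^l]$ occurs just once in $\wedge^l\bbC^p\otimes\wedge^l\bbC^p$, the product $\bfnu_{11}\wedge\eta$ defines a non-zero invariant vector in $\calP_\varsigma^0\otimes\varsigma$.

The vanishing of $\Xi_\eta$ says that $I$ kills this vector whenever the finite data are $K$-invariant. By averaging and the irreducibility of $\pi_f$, the same holds for all finite data. So $I$ vanishes on $\calP\otimes\varsigma$, and hence identically. At the other real places $\pi$ is trivial, and the Gaussian generates the invariants of $\SO(2n)$. This proves the claim.

\emph{Step 3: a non-vanishing theta lift.} Let $\pi^t$ be the conjugate of $\pi$ by an element of $\Or(V)(F)$ of determinant $-1$. Induce $\pi+\pi^t$ from $\Or(V)(F)\SO(V)(\bbA)$ to $\Or(V)(\bbA)$. We obtain a non-zero space of cusp forms on $\Or(V)$ whose theta lift to $\Sp_n$ vanishes. It is stable under twisting by $\prod_{v\in\Sigma}\det_v$, for finite sets $\Sigma$ of even size. Let $\tilde\pi$ be an irreducible constituent.

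By \eqref{eqn:conservation}, at each place at least one of $\tilde\pi_v$ and $\tilde\pi_v\otimes\det$ occurs with $\Sp_n$. At the unramified places $\tilde\pi_v$ itself occurs, since the unramified normalized doubling integral is non-zero. At $v_0$ neither occurs with $\Sp_{n-1}$: by Kudla's theorem on cuspidal supports \cite{Kudla86}, one of the $n$ inducing characters would then be trivial. So both occur with $\Sp_n$ at $v_0$.

Using $v_0$ to adjust the parity of $\Sigma$, we may twist $\tilde\pi$ so that all its local lifts to $\Sp_n$ are non-zero. Its global lifts to $\Sp_i$ for $i<n$ vanish, because of the place $v_0$. In this situation, the criterion of Gan, Qiu and Takeda \cite[\S1]{GQT}, in their case $\epsilon_0=-1$, states that the complete $L$-function $L(s,\tilde\pi)$ is holomorphic at $s=1$, and that the lift to $\Sp_n$ is non-zero if $L(1,\tilde\pi)\ne0$. Local $L$-factors have no zeros, so (2) gives a contradiction.
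\end{proof}

Combining this with Theorem \ref{thm:R}(ii) gives a statement predicted by Beilinson's conjectures.

\begin{corollary}
For $\pi_f$ as in Theorem \ref{thm:middle}, the space $\sfH^+_\bbC[\pi_f]$ lies in the complex span of the regulators of elements of $\CH^n(X,1)$.\qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:R}(iii)]
Let $\mathcal B$ be a quaternion division algebra over $F$, split at $\sigma_1$ and at no other real place. Let $V=\mathcal B$ with the reduced norm. There is an isogeny $\SO(V)\to\mathrm P\mathcal B^\times\times\mathrm P\mathcal B^\times$.

Choose automorphic representations $\Pi_1,\Pi_2$ of $\mathrm P\mathcal B^\times$ attached to Hilbert cusp forms of parallel weight two, and a finite place $v_0$ at which $\mathcal B$ is split, $\Pi_1$ is special and $\Pi_2$ is unramified. The pullback of $\Pi_1\boxtimes\Pi_2$ has a constituent $\pi$ with $\sfH_\bbC[\pi_f]\ne0$ for small $K$.

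Condition (1) holds because neither factor of $\Spin(V)$ acts trivially on $\pi_f$. Condition (2) is the non-vanishing of $L(s,\Pi_1\times\Pi_2)$ at $s=1$ \cite{Shahidi}. The inducing characters at $v_0$ have real exponents $\frac12\pm s$ with $|s|<\frac12$, so (3) holds. Thus $\calR_\bbC\cap\sfH_\bbC[\pi_f]\ne0$.

Each component of $X$ is covered by a product of two Shimura curves. On such a product, the classes in $\sfH_\bbC[\pi_f]$ lie in $H^1(A_1)\otimes H^1(A_2)$ for suitable factors $A_i$ of the Jacobians. By local-global compatibility \cite{Carayol}, above $v_0$ the variety $A_1$ has potentially toric reduction and $A_2$ has potentially good reduction. Hence $\Hom_{\overline\bbQ}(A_1,A_2^\vee)=0$, and $\sfH_\bbC[\pi_f]$ meets the span of the algebraic classes trivially. The last assertion of (iii) follows from Theorem \ref{thm:main}, with $W$ the real span of the algebraic classes.
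\end{proof}

\end{document}
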